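# The braid relations for Rickard complexes in all Kac–Moody types

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Chuang and Rouquier that Rickard complexes satisfy the braid relations. It was known in simply-laced type. We prove it for every generalized Cartan matrix, over every commutative ground ring, and in the homotopy category of the Kac–Moody 2-category itself. The main tool is Vera's categorical Leibniz rule for the adjoint action.

## 1. Introduction

Let $(a_{ij})_{i,j\in I}$ be a generalized Cartan matrix with Weyl group $W$. Put $d_{ij}=-a_{ij}$, and put $\nu_i=\langle h_i,\nu\rangle$ for a weight $\nu$. Let $\mathcal U$ be the idempotent completion of the Kac–Moody 2-category of [Ro], as presented in [Br, Definition 1.1]. It is defined over a commutative ring $\Bbbk$ and depends on polynomials
$$Q_{ij}(u,v)=t_{ij}u^{d_{ij}}+t_{ji}v^{d_{ji}}+\sum_{0\le p<d_{ij},\ 0\le q<d_{ji}}s_{ij}^{pq}u^pv^q=Q_{ji}(v,u),$$
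where the $t_{ij}$ are units. If $d_{ij}=0$, then $Q_{ij}=t_{ij}=t_{ji}$ instead.

The *Rickard complex* $\Theta_i1_\nu$ has the term $F_i^{(\nu_i+r)}E_i^{(r)}1_\nu$ in cohomological degree $r\ge\max(0,-\nu_i)$. These complexes are bounded below. Hence $\Theta_{\mathbf w}=\Theta_{i_l}\cdots\Theta_{i_1}$ is defined for every word $\mathbf w=(i_l,\dots,i_1)$.

Chuang and Rouquier used $\Theta_i$ to prove Broué's conjecture for symmetric groups [CR]. They conjectured that the $\Theta_i$ satisfy the braid relations on every integrable 2-representation [Ro, Conjecture 5.19].

### Previous results

* Cautis and Kamnitzer [CK] proved the braid relations for graded integrable categorical actions of simply-laced type.
* Halacheva, Licata, Losev and Yacobi [HLLY] proved, in simply-laced finite type, that $\Theta_{w_0}$ is t-exact up to shift on isotypic categorifications. The related works [ALLR] and [Mc] also assume simply-laced type.
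* Vera [V2] proved that, over a field, the Rickard complex is invertible in the homotopy category of $\mathcal U(\mathfrak{sl}_2)$.
* Kashiwara–Kim–Oh–Park [KKOP] and Murata [Mu] constructed reflection functors in all symmetrizable types, and Murata proved braid relations for them. Those functors go between subcategories of quiver Hecke modules. They are not defined on general integrable 2-representations.

I know of no earlier proof of the relations of length 4 and 6 for Rickard complexes.

### New results

The symbol $\simeq$ means homotopy equivalence.

**Theorem A.** *Let the Cartan matrix, the ring $\Bbbk$ and the parameters be arbitrary. Let $\mathbf w,\mathbf w'$ be reduced words for $w\in W$. For every weight $\nu$, the following hold as complexes of 1-morphisms of $\mathcal U$.*

1. *$\Theta_{\mathbf w}1_\nu\simeq\Theta_{\mathbf w'}1_\nu$.*
2. *If $w\alpha_i=\alpha_j$, then $\Theta_{\mathbf w}E_i1_\nu\simeq E_j\Theta_{\mathbf w}1_\nu$ and $\Theta_{\mathbf w}F_i1_\nu\simeq F_j\Theta_{\mathbf w}1_\nu$.*

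*For homogeneous parameters these equivalences preserve the grading. In particular, the Chuang–Rouquier conjecture holds.*

**Theorem B.** *In finite type, one can choose homotopy equivalences $\phi_{\mathbf w',\mathbf w}:\Theta_{\mathbf w}\to\Theta_{\mathbf w'}$, for all pairs of words that are equal in the positive braid monoid, such that up to homotopy*
$$\phi_{\mathbf w'',\mathbf w'}\,\phi_{\mathbf w',\mathbf w}=\phi_{\mathbf w'',\mathbf w},\qquad \phi_{\mathbf v'\mathbf w',\mathbf v\mathbf w}=\phi_{\mathbf v',\mathbf v}*\phi_{\mathbf w',\mathbf w}.$$

Here $*$ is horizontal composition. By [De, §1], this gives an action of the braid group in the strong sense on the bounded homotopy category of every integrable 2-representation. We do not prove this coherence outside finite type.

Call an abelian integrable 2-representation *isotypic of lowest weight $-\lambda$* if its weights are $\ge-\lambda$ and every nonzero object is sent to a nonzero object of weight $-\lambda$ by some product of $F_i$'s. This includes the isotypic categorifications of [HLLY]. The next statement extends their Theorem A to all finite types.

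**Corollary C.** *Assume finite type, and let $\Bbbk$ be a field. If $\mathcal C$ is isotypic of lowest weight $-\lambda$, then $\Theta_{w_0}[\operatorname{ht}(-w_0\lambda-\kappa)]$ is t-exact on $D^b(\mathcal C_\kappa)$.*

### Method

Vera [V1] categorified the adjoint action on a monoidal category of quiver Hecke modules, and showed that it obeys a Leibniz rule. We apply this after adding two vertices to the Dynkin diagram.

For a lowest weight module $A$ and a highest weight module $B$, we show that $\Theta_{\mathbf w}(A\circ B)$ is a shifted projective resolution of a product of two extremal modules. That product depends only on $w$. We then show that the objects $A\circ B$ detect homotopy equivalences in $\mathcal U$. No case analysis in rank two is needed.

The approximation of $\dot U1_\nu$ by tensor products of lowest and highest weight modules is due to Lusztig [Lu], and was categorified by Webster [We]. Lemma 4.1 is modelled on the computation for minimal categorifications in [CR, §6].

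## 2. Preliminaries

We write $\mathrm{Ho}$ for homotopy categories, and $X[1]^n=X^{n+1}$. For a word $\mathbf i$, the products $E_{\mathbf i}$ and $F_{\mathbf i}$ have the usual meaning. We drop the index $i$ when it is fixed.

The nilHecke algebra acts on $E^r$ and $F^r$. We realize the divided powers $E^{(r)}$ and $F^{(r)}$ as the split quotients by the images of the crossings $\tau_1,\dots,\tau_{r-1}$. The differential of $\Theta$ is induced by
$$F^{p}\eta E^r:F^pE^r\to F^{p+1}E^{r+1},$$
where $\eta:1\to FE$ is the unit. This is the usual differential: a cup followed by two merges.

We use four known facts.

**(F1)** $E_i$ and $F_i$ are biadjoint, up to grading shift [Br].

**(F2)** If $FA=0$, the $i$-weight of $A$ is $-m$, and $0\le j\le m$, then
$$F^{(s)}E^{(s+j)}A\cong (E^{(j)}A)^{\oplus\binom{m-j}{s}}$$
naturally in $A$, ignoring grading shifts. The same holds with $E,F$ interchanged and weight $m$ [Ro, Lemma 4.14].

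**(F3)** $\Theta_i$ is an autoequivalence of $\mathrm{Ho}^b(\mathcal C)$ for every idempotent complete integrable 2-representation $\mathcal C$ [Ro, Theorem 5.18]. In particular, the set of weights of $\mathcal C$ is $W$-stable.

**(F4)** The 2-morphisms $E_{\mathbf i}1_\nu\to E_{\mathbf j}1_\nu$ are spanned by quiver Hecke diagrams multiplied by monomials in the positive-degree bubbles of the rightmost region [KL2, §3.2]; see also [BE, §8]. The straightening proof works over any ring. The appendix checks the one step in which the form of $Q_{ij}$ matters.

### Reduction to finite type

It is enough to prove Theorem A in finite type. For part (1), this follows from Matsumoto's theorem and the natural 2-functors from the 2-categories of rank two subdiagrams.

For part (2), use induction on $\ell(w)$. If $w\ne1$, choose $k$ with $w\alpha_k<0$. Write $w=w'u$, where $1\neq u\in\langle s_i,s_k\rangle$, both $w'\alpha_i$ and $w'\alpha_k$ are positive, and lengths add. Since $w'(u\alpha_i)$ is simple, $u\alpha_i$ is a simple root $\alpha_{i'}$. The element $us_i=s_{i'}u$ then has reduced words ending in both $i$ and $k$, so $\langle s_i,s_k\rangle$ is finite. Apply the finite type case to $u$ and induction to $w'$.

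**From now on the Cartan matrix has finite type**, with symmetrizing integers $d_i$. By base change, we may take the ground ring to be the universal one,
$$\Bbbk=K[s_{ij}^{pq}],\qquad K=\mathbb Z[t_{ij}^{\pm1}],$$
with the identifications required by $Q_{ij}(u,v)=Q_{ji}(v,u)$. The ring $K$ is a noetherian unique factorization domain.

Give dots of colour $i$ degree $2d_i$, and grade $\Bbbk$ so that each $Q_{ij}$ is homogeneous. Since $\min(d_{ij},d_{ji})\le1$, every $s_{ij}^{pq}$ has positive degree. Thus $\mathcal U$ is graded and $\Bbbk_0=K$. As usual, the $r$-th term of $\Theta_i$ is shifted by $d_ir$ in the direction that makes the differential have degree zero.

We write $\mathrm{HOM}$ and $\mathrm{END}$ for morphisms of all degrees, and $\mathrm{Hom}$ and $\mathrm{End}$ for those of degree zero. The symbol $\approx$ means isomorphism up to an internal grading shift.

## 3. A monoidal 2-representation

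Fix dominant weights $\lambda,\mu$. Enlarge the Cartan datum by two orthogonal simple roots $\alpha_a,\alpha_b$ of square length 2, with
$$(\alpha_i,\alpha_a)=-d_i\lambda_i,\qquad(\alpha_i,\alpha_b)=-d_i\mu_i.$$
Put $Q_{ia}=u^{\lambda_i}-v^{d_i\lambda_i}$, or $Q_{ia}=1$ if $\lambda_i=0$. Define $Q_{ib}$ in the same way from $\mu$, and put $Q_{ab}=1$. For $i,j\in I$, use $Q_{ij}$ with all $s_{ij}^{pq}$ set to zero.

Let $R=\bigoplus_\gamma R(\gamma)$ be the resulting quiver Hecke algebra over $K$, with strands numbered from left to right. The convolution product $X\circ Y$ is exact in both variables.

Let $\bar R$ be the quotient of $R$ by the idempotents of all words whose last letter lies in $I$. Let $\mathcal V$ be the category of finitely generated graded $\bar R$-modules. For $i\in I$, define two functors:

* $E_iX$ is the largest quotient of $R(\alpha_i)\circ X$ that lies in $\mathcal V$.
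* $F_iX$ is the part of $X$ on words beginning with $i$, as a module for the remaining strands, with the usual grading shift.

We use the second definition for arbitrary $R$-modules as well. The module $E_{\mathbf i}X$ is the largest quotient in $\mathcal V$ of $R(\beta)e(\mathbf i)\circ X$. Dots and crossings act on it by right multiplication on the first factor. The unit $X\to F_iE_iX$ is $v\mapsto[1\otimes v]$.

### Vera's theorems

Let $\mathcal H[i]$ be the category of finitely generated graded $R$-modules with no words ending in $i$. Let $\mathrm{ad}_iX$ be the largest quotient of $R(\alpha_i)\circ X$ in $\mathcal H[i]$. The following statements are proved in [V1, Theorems 1.1–1.3 and §4], over a commutative ground ring.

* $\mathcal H[i]$ is a monoidal Serre subcategory. The functors $\mathrm{ad}_i$ and $F_i$, with the above natural transformations, make it an integrable $\mathfrak{sl}_2$ 2-representation.
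* If $X\in\mathcal H[i]$ has $n$ strands, there is an exact sequence
$$0\to X\circ R(\alpha_i)\to R(\alpha_i)\circ X\to\mathrm{ad}_iX\to0,\tag{1}$$
whose first map is $v\otimes1\mapsto\tau_n\cdots\tau_1(1\otimes v)$.
* *Leibniz rule.* For $X,Y\in\mathcal H[i]$, there is an exact sequence
$$0\to X\circ\mathrm{ad}_iY\to\mathrm{ad}_i(X\circ Y)\to(\mathrm{ad}_iX)\circ Y\to0,\tag{2}$$
whose last map is the canonical quotient map.

Grading shifts are omitted in (1) and (2).

### The Mackey filtration

Put $H_p=R(p\alpha_i)$. By [KL1, Proposition 2.18], $F^p(X\circ Y)$ has an increasing filtration with subquotients
$$H_p\otimes_{H_{p-k}\otimes H_k}(F^{p-k}X\circ F^kY),\qquad k=0,\dots,p.$$
Taking the quotient by the images of the crossings is exact on $H_p$-modules. Therefore $F^{(p)}(X\circ Y)$ has a filtration with
$$\operatorname{gr}_kF^{(p)}(X\circ Y)\approx F^{(p-k)}X\circ F^{(k)}Y.\tag{3}$$
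The element $v\otimes v'$ on the right corresponds to the class of $\tau_\pi(v\otimes v')$. Here $\pi$ moves the first $k$ strands of $Y$ to the left, past all but the first $p-k$ strands of $X$.

**Lemma 3.1.** *The category $\mathcal V$ is monoidal and is an integrable 2-representation of $\mathcal U$. If $E_iB=0$ for every letter $i$ of $\mathbf i$, then the canonical map*
$$E_{\mathbf i}(X\circ B)\to(E_{\mathbf i}X)\circ B\tag{4}$$
*is an isomorphism, compatible with dots and crossings.*

*Proof.* We have $\mathcal V=\bigcap_{i\in I}\mathcal H[i]$, so $\mathcal V$ is monoidal. For $j\ne i$, the module $R(\alpha_i)$ lies in $\mathcal H[j]$. Hence $\mathrm{ad}_i$ preserves $\mathcal V$ and equals $E_i$ there. The quiver Hecke relations hold by construction. The rank one relations and integrability are Vera's theorem.

It remains to show that $E_jF_iX\to F_iE_jX$ is invertible for $i\ne j$. This map is $[1\otimes v]\mapsto\tau_1[1\otimes v]$. By (3), there are isomorphisms
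$$F_iX\circ R(\alpha_j)\to F_i(X\circ R(\alpha_j)),\qquad R(\alpha_j)\circ F_iX\to F_i(R(\alpha_j)\circ X),$$
given by $v\otimes1\mapsto v\otimes1$ and $1\otimes v\mapsto\tau_1(1\otimes v)$. They intertwine the first maps of the sequences (1) for the colour $j$. The induced isomorphism of cokernels is the required map.

Finally, (4) follows by iterating (2). It is induced by the identity of $R(\beta)e(\mathbf i)\circ X\circ B$, which gives the compatibility. ∎

Over a field, an action for an arbitrary set of vertices is also constructed in [Mu].

By (F1), the functors $E_i,F_i$ are exact and preserve projective $\bar R$-modules. Let $\mathcal V_a$, $\mathcal V_b$ and $\mathcal V_{ab}$ be the parts of $\mathcal V$ in which the indicated new letters occur exactly once, and no other new letter occurs. The dots $z_a,z_b$ on these strands are central, and the action is linear over them.

The weights of these three 2-representations are bounded below by $-\lambda$, $-\mu$ and $-\lambda-\mu$ respectively. By (F3), each has finitely many weights.

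### Extremal modules

**Lemma 3.2.** *Let $\kappa$ be a weight of an integrable 2-representation, and suppose that $\kappa-\alpha_i$ is not a weight. Then $m=-\kappa_i\ge0$. On this 2-representation,*
$$\Theta_i1_\kappa\approx E_i^{(m)}[-m],\qquad\Theta_i1_{s_i\kappa}= F_i^{(m)}.$$
*The two divided powers are inverse equivalences between the weight categories $\kappa$ and $s_i\kappa$.*

*Proof.* If $\kappa_i>0$, then $1_\kappa$ would be a summand of $E_iF_i1_\kappa=0$. So $m\ge0$. By (F3), $s_i\kappa+\alpha_i$ is not a weight. Hence all other terms of the two complexes vanish. Now apply (F2) with $j=0$ and $s=m$. ∎

Consider a weight $\kappa=-w\lambda$ of $\mathcal V_a$. If $w^{-1}\alpha_i>0$, then $\kappa-\alpha_i$ is not a weight, because $w^{-1}(\kappa-\alpha_i)<-\lambda$. Similarly, if $w^{-1}\alpha_i<0$, then $\kappa+\alpha_i$ is not a weight. So Lemma 3.2 applies along every edge of the orbit. In particular, $F_i$ kills the weight category $\kappa$ when $\kappa_i\le0$, and $E_i$ kills it when $\kappa_i\ge0$.

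The weight category $-\lambda$ consists of the finitely generated graded $K[z_a]$-modules. Every weight category in its orbit is therefore $K[z_a]$-linearly equivalent to this one.

If $\Lambda$ is a nonnegatively graded algebra with $\Lambda_0=K$, every finitely generated graded projective $\Lambda$-module is $\Lambda\otimes_KL$ for a graded projective $K$-module $L$. Projective $K$-modules of rank one are free. It follows that each weight category in the orbit has a projective object with $\mathrm{END}=K[z_a]$, and that this object is unique up to $\approx$.

We call it the **extremal module** of that weight. By Lemma 3.2, $\Theta_i$ sends an extremal module to an extremal module placed in a single cohomological degree. The same statements hold in $\mathcal V_b$.

## 4. The Rickard complex of a product

In this section $i$ is fixed, and "weight" means $i$-weight.

**Lemma 4.1.** *Let $A\in\mathcal V$ have weight $-m\le0$, with $FA=0$. For $j\in\mathbb Z$, let $T_j$ be the complex with term $F^{(r-j)}E^{(r)}A$ in degree $r$ and differential induced by $\eta$. Then $T_j$ is acyclic for $j\ne m$, and $T_m=E^{(m)}A[-m]$.*

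*Proof.* We ignore internal gradings. Let $\mathrm{Pol}_r=K[x_1,\dots,x_r]$ be the polynomial representation of $H_r$, on which $\tau_k$ acts as the divided difference $\partial_k$. Then $E^{(r)}A$ is a quotient of $\mathrm{Pol}_r\circ A$. Write $[f\otimes v]$ for the image of $f\otimes v$. The differential is induced by
$$u:E^{(r)}A\to FE^{(r+1)}A,\qquad[f(x_1,\dots,x_r)\otimes v]\mapsto[f(x_2,\dots,x_{r+1})\otimes v].$$

*Step 1: relations.* Since $FA=0$, the $\mathfrak{sl}_2$ relation gives $FEA=\bigoplus_{c<m}[x^c\otimes A]$. So for each $v\in A$ there are elements $v_c\in A$ with $[x^m\otimes v]=\sum_{c<m}[x^c\otimes v_c]$.

Apply $u^{r-1}$ and then $f\tau_k\cdots\tau_{r-1}$, where $f\in\mathrm{Pol}_r$ and $1\le k\le r$. This gives
$$[f\,\mathsf h_{m-r+k}(x_k,\dots,x_r)\otimes v]=\sum_{c<m}[f\,\mathsf h_{c-r+k}(x_k,\dots,x_r)\otimes v_c],\tag{5}$$
where $\mathsf h_d$ is the complete symmetric polynomial of degree $d$.

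Taking $r=m+1$ and $k=1$ shows that $E^{(m+1)}A=0$. This settles the cases $j\ge m$. By (3), $F^s(\mathrm{Pol}_r\circ A)=(F^s\mathrm{Pol}_r)\circ A$, which is zero for $s>r$. This settles the cases $j<0$.

*Step 2: a Koszul complex.* Let $0\le j<m$ and $r=s+j$. For $f\in\mathrm{Pol}_s$, define a module map
$$\psi_f:E^{(j)}A\to F^{(s)}E^{(r)}A,\qquad y\mapsto f\cdot u^s(y).$$
For $k<s$ we have $\tau_ku^s(y)=0$, and hence $\partial_k(f)u^s(y)=\tau_kfu^s(y)$. So $\psi_{\partial_kf}=0$.

Every polynomial that is symmetric in $x_k,x_{k+1}$ lies in the image of $\partial_k$. Thus $\psi_f$ depends only on the image of $f$ in $\bigwedge^sK[x]$. Let $V$ be the $K$-span of $1,x,\dots,x^{m-j-1}$. We obtain a chain map
$$\psi:\Big(\textstyle\bigwedge^{\bullet-j}V\Big)\otimes_KE^{(j)}A\to T_j,$$
where the differential on the left is $1\wedge-$. The left side is contractible, since $1$ belongs to a basis of $V$.

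*Step 3: $\psi$ is an isomorphism.* Both sides vanish in degrees $r>m$, so let $r\le m$. By Step 1, $F^sE^{(r)}A$ is generated by the elements $[f\otimes v]$ with $f\in\mathrm{Pol}_r$.

For $k\le s$, relation (5) is monic in $x_k$ of degree $m-r+k\le m-j$. Apart from the multiplier $f$, it does not involve $x_1,\dots,x_{k-1}$. Using it for $k=1,\dots,s$ in turn, we can make the exponents of $x_1,\dots,x_s$ less than $m-j$. Hence $\psi$ is surjective.

By (F2), the source and target of $\psi$ in each degree are isomorphic noetherian modules. A surjection between such modules is bijective. ∎

**Proposition 4.2.** *Let $A,B\in\mathcal V$ have weights $-m\le0$ and $n\ge0$, with $FA=0$ and $EB=0$. Then $\Theta(A\circ B)$ has cohomology only in degree $m$, and*
$$H^m\big(\Theta(A\circ B)\big)\approx E^{(m)}A\circ F^{(n)}B.$$

*Proof.* By the Leibniz isomorphism (4), the term of degree $r$ is
$$F^{(n-m+r)}\big(E^{(r)}A\circ B\big).$$
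The differential is induced by the module map
$$E^{(r)}A\circ B\to F(E^{(r+1)}A\circ B),\qquad v\otimes v'\mapsto u(v)\otimes v'.$$

Filter each term as in (3). The differential sends $\tau_\pi(v\otimes v')$ to $\tau_{1\times\pi}(u(v)\otimes v')$, where $1\times\pi$ has an extra vertical strand on the left. This is exactly the shuffle used in (3) in degree $r+1$, for the same $k$.

So the differential preserves the filtration, and the $k$-th graded complex is
$$T_{m-n+k}\circ F^{(k)}B.$$
By Lemma 4.1 and the exactness of convolution, this complex is acyclic unless $k=n$. For $k=n$ it is $E^{(m)}A\circ F^{(n)}B$, placed in degree $m$. ∎

## 5. Objects that detect homotopy equivalences

Fix a weight $\nu$. Let $\rho$ be the sum of the fundamental weights. Take $N\ge1$ large enough that $\xi=N\rho+\nu$ is dominant, and apply Section 3 with
$$\lambda=N\rho,\qquad\mu=-w_0\xi.$$
Let $A_w\in\mathcal V_a$ and $B_w\in\mathcal V_b$ be the extremal modules of weights $-w\lambda$ and $w\xi$. Thus $A_1=R(\alpha_a)$, and every $E_i$ kills $B_1$. Put
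$$P_N=A_1\circ B_1\in\mathcal V_{ab}.$$

This object has weight $\nu$. It is projective, because $\mathrm{HOM}(P_N,M)=\mathrm{HOM}(B_1,e(a,*)M)$ is exact in $M\in\mathcal V$. Here $e(a,*)$ is the idempotent of the words beginning with $a$.

**Lemma 5.1.** *Let $\beta$ be a sum of $n$ simple roots from $I$, and let $E_\beta$ be the direct sum of the $E_{\mathbf i}$ of weight $\beta$. The action of dots and crossings gives an isomorphism*
$$R(\beta)[z_a,z_b]\big/\big(Q_{i_n,a}(x_n,z_a)e(\mathbf i)\big)_{\mathbf i}\ \xrightarrow{\ \sim\ }\ \mathrm{END}(E_\beta P_N).$$
*For $\beta=0$ this means $\mathrm{END}(P_N)=K[z_a,z_b]$.*

*Proof.* Put $X=E_\beta A_1=\bar R(\beta+\alpha_a)$. By (4), $E_\beta P_N=X\circ B_1$.

Every word of $X$ ends in $a$. So the trivial shuffle is the only shuffle with a word of $B_1$ that has $a$ among its first $n+1$ letters. Frobenius reciprocity and projectivity now give
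$$\mathrm{END}(X\circ B_1)=\mathrm{END}(X)\otimes_K\mathrm{END}(B_1)=\mathrm{END}(X)[z_b].$$

Let $e\in R(\beta+\alpha_a)$ be the idempotent of the words ending in $a$. Then
$$\bar R(\beta+\alpha_a)=eRe/eR(1-e)Re.$$
By the PBW basis theorem, $eRe=R(\beta)[z_a]$, and the ideal is generated by the elements
$$\tau_n\cdots\tau_k\,\tau_k\cdots\tau_n\,e(\mathbf i,a)=\prod_{t=k}^nQ_{i_t,a}(x_t,z_a)\,e(\mathbf i,a),\qquad1\le k\le n.$$
Each of these is a multiple of the one with $k=n$. ∎

Let $\mathcal A=\mathcal U1_\nu$ be the 2-representation formed by the 1-morphisms with source $\nu$. Put $Z=\mathrm{END}(1_\nu)$, which acts centrally on $\mathcal A$. By (F4), $Z$ is nonnegatively graded and $Z_0$ is a quotient of $K$. Evaluation on $P_N$ shows that $Z_0=K$.

**Lemma 5.2.** *Let $X,Y\in\mathcal A$. For every object $M$ of weight $\nu$ in a graded 2-representation, $\mathrm{HOM}(XM,YM)$ is a retract of a finite direct sum of shifts of spaces $\mathrm{HOM}(E_{\mathbf i}M,E_{\mathbf j}M)$. The words and shifts depend only on $X$ and $Y$. The inclusion and retraction commute with morphisms of 2-representations.*

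*Proof.* By (F1), $\mathrm{HOM}(XM,YM)=\mathrm{HOM}(M,X^\vee YM)$, where $X^\vee$ is the right adjoint of $X$.

Each $E_iF_j$ is a summand of a sum of shifts of $F_jE_i$ and identities. Induct on the length of a word, and then on the number of pairs consisting of an $E$ to the left of an $F$. This shows that $X^\vee Y$ is a summand of a finite sum of shifts of words $F_{\mathbf i}E_{\mathbf j}1_\nu$. Now move $F_{\mathbf i}$ to the first argument by adjunction. ∎

Together with (F4), this shows that every $\mathrm{HOM}_{\mathcal A}(X,Y)$ is bounded below in degree.

Let $\mathcal J_N$ be the smallest ideal of $\mathcal A$ that is stable under the left action of $\mathcal U$ and contains $Z_{\ge N}$ and the morphisms $x^N\in\mathrm{END}(E_i1_\nu)$ for all $i$. Then $\mathcal J_{N+1}\subset\mathcal J_N$. Define 2-representations
$$\mathcal A_N=\mathcal A/\mathcal J_N,\qquad\bar{\mathcal A}_N=\mathcal A_N/Z_{>0}\mathcal A_N.$$
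We pass to their idempotent completions when applying (F3).

**Lemma 5.3.**

1. *For fixed $X,Y$, the map $\mathrm{Hom}_{\mathcal A}(X,Y)\to\mathrm{Hom}_{\mathcal A_N}(X,Y)$ is bijective for large $N$.*
2. *Evaluation on $P_N$ gives isomorphisms*
$$\mathrm{HOM}_{\bar{\mathcal A}_N}(X,Y)\xrightarrow{\ \sim\ }\mathrm{HOM}(XP_N,YP_N)/(z_a,z_b).$$
3. *$\mathcal A_N$ and $\bar{\mathcal A}_N$ have finitely many weights. In particular, they are integrable.*

*Proof.* (1) The space $\mathcal J_N(X,Y)$ is spanned by $\mathrm{HOM}(X,Y)Z_{\ge N}$ and by composites
$$X\xrightarrow{g}GE_i1_\nu\xrightarrow{Gx^N}GE_i1_\nu\xrightarrow{f}Y.$$
Put $c=F_ix^N\circ\eta:1_\nu\to F_iE_i1_\nu$, and let $\varepsilon$ be the counit. By the adjunction identity, such a composite equals
$$(f\circ G\varepsilon E_i\circ gF_iE_i)\circ Xc.$$
It therefore lies in $\mathrm{HOM}(XF_iE_i1_\nu,Y)\circ Xc$. The HOM spaces involved are bounded below and independent of $N$, while the degree of $c$ tends to infinity with $N$. So $\mathcal J_N(X,Y)$ vanishes in degree zero for large $N$.

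(2) Reducing all morphism spaces of $\mathcal V_{ab}$ modulo $(z_a,z_b)$ gives an additive 2-representation. By Lemma 5.1, evaluation on $P_N$ in this quotient kills $Z_{>0}$ and the morphisms $x^N$. So it factors through $\bar{\mathcal A}_N$. Consider
$$R(\beta)/(x_n^N)\to\mathrm{END}_{\bar{\mathcal A}_N}(E_\beta1_\nu)\to\mathrm{END}(E_\beta P_N)/(z_a,z_b),$$
where the first term is $K$ if $\beta=0$. The first map is surjective by (F4). The composite is bijective by Lemma 5.1. Hence the second map is bijective. Lemma 5.2 extends this to all $X,Y$.

(3) For $\bar{\mathcal A}_N$ this follows from (2), since $\mathcal V_{ab}$ has finitely many weights. The ideal $Z_{>0}\mathcal A_N$ is nilpotent. So an object of $\mathcal A_N$ that vanishes in $\bar{\mathcal A}_N$ is already zero. ∎

**Proposition 5.4.** *Let $X\in\mathcal A$, let $\mathbf w$ be any word, and put $C'=\Theta_{\mathbf w}X$. Let $C$ be any composite of Rickard complexes and 1-morphisms, with source $\nu$.*

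1. *The map $\mathrm{End}(X)\to\mathrm{End}_{\mathrm{Ho}(\mathcal A)}(C')$ is bijective.*
2. *If $C(P_N)\simeq C'(P_N)$ for all large $N$, then $C\simeq C'$ over $\mathcal A$.*

*Proof.* Assume the hypothesis of (2). Part (1) will follow from the case $C=C'$.

*Step 1: the quotient $\bar{\mathcal A}_N$.* By Lemma 5.3(2), $C\simeq C'$ over $\bar{\mathcal A}_N$.

*Step 2: lifting to $\mathcal A_N$.* By Lemma 5.3(3), $C$ is bounded over $\mathcal A_N$. By (F3), there is a bounded complex $D$ with $\Theta_{\mathbf w}D\simeq C$ over $\mathcal A_N$. Step 1 and (F3) give $D\simeq X$ over $\bar{\mathcal A}_N$. We claim that $D\simeq X$ over $\mathcal A_N$ as well.

View $X$ and the terms of $D$ as finitely generated projective modules over $\mathrm{End}_{\mathcal A_N}(X\oplus\bigoplus_kD^k)$. Passing to $\bar{\mathcal A}_N$ is then reduction modulo a nilpotent ideal.

If the top term of $D$ has positive cohomological degree, the last differential is split surjective modulo this ideal. It is then split surjective, and we can remove a contractible summand. Dually, we remove the terms of negative degree. What remains is a projective module in degree zero that is isomorphic to $X$ modulo a nilpotent ideal. It is therefore isomorphic to $X$.

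This proves the claim, so $C\simeq C'$ over $\mathcal A_N$.

*Step 3: the limit.* For $C_1,C_2\in\{C,C'\}$, let $M_N$ be the Hom complex over $\mathcal A_N$:
$$M_N^n=\prod_k\mathrm{Hom}_{\mathcal A_N}(C_1^k,C_2^{k+n}).$$
Let $M$ be the Hom complex over $\mathcal A$. The maps $M_{N+1}\to M_N$ are surjective, and $M=\varprojlim M_N$ by Lemma 5.3(1).

Step 2 for $N+1$, together with (F3), identifies $H^n(M_{N+1})\to H^n(M_N)$ with
$$\mathrm{Hom}_{\mathrm{Ho}(\mathcal A_{N+1})}(X,X[n])\to\mathrm{Hom}_{\mathrm{Ho}(\mathcal A_N)}(X,X[n]).$$
Both groups vanish for $n\ne0$. For $n=0$, the map is bijective for large $N$ by Lemma 5.3(1). The Milnor exact sequence
$$0\to{\varprojlim}^1H^{n-1}(M_N)\to H^n(M)\to\varprojlim H^n(M_N)\to0$$
now gives $H^0(M)\cong H^0(M_N)$ for large $N$.

Thus $\mathrm{Ho}(\mathcal A)\to\mathrm{Ho}(\mathcal A_N)$ is fully faithful on $\{C,C'\}$ for large $N$. With Step 2 this proves (2). With (F3) and Lemma 5.3(1) it proves (1). ∎

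## 6. Proofs of the main results

Keep the notation of Section 5. For a reduced word $\mathbf w=(i_l,\dots,i_1)$ of $w$, put $y_t=s_{i_t}\cdots s_{i_1}$. The roots $\beta_t=y_{t-1}^{-1}\alpha_{i_t}$ are the positive roots that $w$ makes negative.

We will determine internal grading shifts by decategorifying. Consider the Grothendieck group of graded projective modules in $\mathcal V_{ab}$, after extending scalars from $K$ to its fraction field. It is free over $\mathbb Z[q^{\pm1}]$, and over $\mathbb Q(q)$ it is an integrable module for the quantum group. The classes $[P_N]$ and $[E_iP_N]$ are nonzero by Lemma 5.1.

The complex $\Theta_i$ acts on this group by $\sum_r(-q^{\pm d_i})^rF_i^{(\kappa_i+r)}E_i^{(r)}$ in weight $\kappa$, where the sign depends on the shift convention. This is one of Lusztig's symmetries $T_i$; see [Lu, §5.2] and [HLLY, §2.2]. The $T_i$ are invertible and satisfy the braid relations. They also satisfy $T_wE_i=E_jT_w$ when $w\alpha_i=\alpha_j$ [Lu, Chapters 37–40].

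### Proof of Theorem A(1)

Since $\lambda$ and $\xi$ are dominant, $F_{i_t}A_{y_{t-1}}=0$ and $E_{i_t}B_{y_{t-1}}=0$. Proposition 4.2 and Lemma 3.2 give, in $D^b(\mathcal V)$,
$$\Theta_{i_t}(A_{y_{t-1}}\circ B_{y_{t-1}})\approx(A_{y_t}\circ B_{y_t})[-m_t],\qquad m_t=\langle h_{i_t},y_{t-1}\lambda\rangle.$$
Rickard complexes preserve quasi-isomorphisms, because their terms are exact functors. By induction on $t$,
$$\Theta_{\mathbf w}(P_N)\approx(A_w\circ B_w)[-h]\quad\text{in }D^b(\mathcal V),\qquad h=\operatorname{ht}(\lambda-w\lambda).\tag{6}$$

The right side depends only on $w$. The left side is a bounded complex of projective modules. Hence $\Theta_{\mathbf w}(P_N)\simeq q^c\,\Theta_{\mathbf w'}(P_N)$ for some integer $c$. Taking classes gives $T_w[P_N]=q^cT_w[P_N]\ne0$, so $c=0$.

This holds for all large $N$. Proposition 5.4 with $X=1_\nu$ completes the proof. ∎

### Proof of Theorem A(2)

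Put $\kappa=-\lambda+\alpha_i$. Since $w\alpha_i>0$, no $\beta_t$ equals $\alpha_i$. Therefore $\kappa-\beta_t$ is not a weight of $\mathcal V_a$, and neither is $y_{t-1}\kappa-\alpha_{i_t}$.

So Lemma 3.2 applies at each step. It shows that $\Theta_{\mathbf w}$ acts on the weight category $\kappa$ of $\mathcal V_a$ as $G[-h']$, where $G$ is a $K[z_a]$-linear equivalence onto the weight category $w\kappa$. Here
$$h'=\operatorname{ht}(w\kappa-\kappa)=h+\operatorname{ht}(\alpha_j-\alpha_i)=h.$$

We have $E_iB_1=0$. Also $E_jB_w=0$, because $\langle h_j,w\xi\rangle=\xi_i\ge0$. By (4), (6) and Proposition 4.2,
$$\Theta_{\mathbf w}E_i(P_N)\approx(GE_iA_1\circ B_w)[-h],\qquad E_j\Theta_{\mathbf w}(P_N)\approx(E_jA_w\circ B_w)[-h]$$
in $D^b(\mathcal V)$. We claim that $GE_iA_1\approx E_jA_w$.

The weight category $\kappa$ consists of the graded modules over $\Lambda=K[x,z_a]/(Q_{ia})$, and $E_iA_1=\Lambda$. This ring is free of rank $N$ over $K[z_a]$. Write the projective module $G^{-1}E_jA_w$ as $\Lambda\otimes_KL$.

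The module $A_w$ has $j$-weight $-N$ and is killed by $F_j$. So $\mathrm{END}(E_jA_w)\approx\mathrm{HOM}(A_w,F_jE_jA_w)$ has rank $N$ over $K[z_a]$. Hence $L$ has rank one, which proves the claim.

As in part (1), the two complexes are now homotopy equivalent up to a grading shift. The shift is zero because $T_wE_i[P_N]=E_jT_w[P_N]\ne0$. Proposition 5.4 with $X=E_i1_\nu$ proves the relation for $E$, for every $\nu$.

For the relation for $F$, work in the bounded homotopy category of projective objects of $\mathcal V_{ab}$. There $\Theta_{\mathbf w}$ is invertible. Taking right adjoints in $\Theta_{\mathbf w}E_i\cong E_j\Theta_{\mathbf w}$ gives $\Theta_{\mathbf w}F_i\cong F_j\Theta_{\mathbf w}$. The grading shifts in the two adjunctions agree, since $d_i=d_j$ and $wh_i=h_j$. Evaluate on $P_N$ and apply Proposition 5.4 with $X=F_i1_\nu$. ∎

### Proof of Theorem B

Fix an orbit $W(-\lambda)$, where $\lambda$ is now any dominant weight. Choose an extremal module $L_\kappa\in\mathcal V_a$ for each $\kappa$ in the orbit. The complex $\Theta_iL_\kappa$ has a single nonzero term. Choose a homogeneous isomorphism $\gamma_{i,\kappa}$ from that term to $L_{s_i\kappa}$.

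By composition, every word $\mathbf w$ gives an isomorphism $\gamma_{\mathbf w,\kappa}$ from the single term of $\Theta_{\mathbf w}L_\kappa$ to $L_{w\kappa}$. These satisfy
$$\gamma_{\mathbf v\mathbf w,\kappa}=\gamma_{\mathbf v,w\kappa}\circ\Theta_{\mathbf v}(\gamma_{\mathbf w,\kappa}).\tag{7}$$

Let $\mathbf w,\mathbf w'$ be equal in the positive braid monoid. By Theorem A and Proposition 5.4(1), the space $\mathrm{Hom}_{\mathrm{Ho}}(\Theta_{\mathbf w}1_\kappa,\Theta_{\mathbf w'}1_\kappa)$ is free of rank one over $K$, generated by a homotopy equivalence. Since $\mathrm{End}(L_\kappa)=K$, evaluation on $L_\kappa$ maps this space bijectively onto $\mathrm{Hom}(\Theta_{\mathbf w}L_\kappa,\Theta_{\mathbf w'}L_\kappa)$.

The isomorphism $\gamma_{\mathbf w',\kappa}^{-1}\gamma_{\mathbf w,\kappa}$ has degree zero. Indeed, a degree-zero isomorphism between these objects exists, and all units of $K[z_a]$ have degree zero. Define $\phi_{\mathbf w',\mathbf w}1_\kappa$ to be the unique preimage of $\gamma_{\mathbf w',\kappa}^{-1}\gamma_{\mathbf w,\kappa}$. It is a homotopy equivalence.

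Both required identities can be checked on $L_\kappa$. The first is immediate. The second follows from (7) and the naturality of $\phi_{\mathbf v',\mathbf v}$ with respect to $\gamma_{\mathbf w',\kappa}$. Base change gives the result over every ground ring. ∎

### Proof of Corollary C

Over a field, $\Theta_iE_i\simeq F_i\Theta_i[1]$ up to an internal shift [V2, Theorem 1.3]. That paper uses the opposite sign for cohomological shifts.

Put $\alpha_{i^*}=-w_0\alpha_i$. We have $\Theta_{w_0}\simeq\Theta_{w_0s_i}\Theta_i$ and $w_0s_i\alpha_i=\alpha_{i^*}$. So Theorem A gives, up to an internal shift,
$$\Theta_{w_0}E_i\simeq F_{i^*}\Theta_{w_0}[1].$$

If $A$ has weight $-\lambda$, Lemma 3.2 shows that $\Theta_{w_0}A$ is concentrated in degree $\operatorname{ht}(\lambda-w_0\lambda)$. Hence, if $E_{\mathbf i}A$ has weight $\kappa$, the complex $\Theta_{w_0}E_{\mathbf i}A$ has cohomology only in degree $h=\operatorname{ht}(-w_0\lambda-\kappa)$.

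Let $X\in\mathcal C_\kappa$. Summing the counits over all words of weight $\kappa+\lambda$ gives a map $Y\to X$, where $Y$ is a finite sum of objects $E_{\mathbf i}A$ as above. Its cokernel is killed by every product of $F_i$'s that lands in weight $-\lambda$. So the cokernel is zero.

Let $X'$ be the kernel of $Y\to X$. For $n>h$ we get
$$H^n(\Theta_{w_0}X)\cong H^{n+1}(\Theta_{w_0}X').$$
Since $\mathcal C$ has finitely many weights, $\Theta_{w_0}$ is a bounded complex of functors on it. Iterating the isomorphism shows that these groups vanish.

Dually, by (F1), $X$ embeds in a finite sum of objects $E_{\mathbf i}A$. This gives the vanishing for $n<h$. ∎

## Appendix. Bubble slides for arbitrary parameters

Fact (F4) is usually stated for homogeneous parameters. The Khovanov–Lauda relations hold over every ring and for all parameters by [Br]. The proof of (F4) uses them to remove curls and double crossings, and to move dots and crossings, modulo diagrams with fewer crossings. These steps do not depend on the form of $Q_{ij}$.

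The remaining step moves an $i$-bubble across a strand $E_j1_\nu$ with $j\ne i$. We verify it for arbitrary $Q_{ij}$.

Let $x$ be the dot on the strand. Put $Q(u)=Q_{ij}(u,x)$, $n=\nu_i$ and $m=d_{ij}-n$. Let $f(u)$ and $g(u)$ be the generating series in $u^{-1}$ of the clockwise $i$-bubbles on the left and on the right. Their leading terms are $u^m$ and $u^{-n}$. The counterclockwise series are $f^{-1}$ and $g^{-1}$. In each series, the coefficient of $u^{-c-1}$ with $c\ge0$ is the bubble with $c$ dots.

We must show that the coefficients of $f$ lie in the algebra generated by $x$ and the coefficients of $g$. Pulling a bubble through the strand gives, up to unit scalars,
$$[f]_{<0}=[Qg]_{<0},\qquad[Qf^{-1}]_{<0}=[g^{-1}]_{<0}.$$
The first identity proves the assertion if $m\le0$. The second proves it if $n\le0$, since $Qf^{-1}$ has degree $n$.

Suppose that $m,n>0$, and put $\psi=[Qf^{-1}]_{\ge0}$. Take the braid relation on $E_iE_jE_i$. Close the left strand to the left, and close the right strand to the right with $c<n$ dots. Each of the two terms with three crossings contains a curl that vanishes. The polynomial term therefore gives
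$$\operatorname{Res}_u u^cg(u)\psi(u)=0\qquad(0\le c<n).$$
Thus $g\psi$ is a unit scalar plus $O(u^{-n-1})$, so $\psi$ is a unit multiple of $[g^{-1}]_{\ge0}$. All coefficients of $Qf^{-1}$, and hence of $f$, therefore lie in the required algebra. The slide in the other direction is symmetric.
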